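\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\Sing}{\operatorname{Sing}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Analyticity of segregated interfaces]{Uniform analyticity of segregated interfaces outside a set of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider positive solutions of
\[\Delta u_{i,\beta}=\beta u_{i,\beta}\sum_{j\neq i}u_{j,\beta}^2,\quad 1\leq i\leq N,\]
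as $\beta\to+\infty$. Flat interfaces are shown to be real analytic uniformly in $\beta$: they extend to a fixed complex neighborhood and converge there. Without any flatness hypothesis, the points of the interface with radius of analyticity at most $r$ can be covered by $Cr^{2-n}$ balls of radius $r$, with $C$ independent of $\beta$ and $r$. This bound is optimal. It implies that the interfaces have locally uniformly bounded area, and that their area measures converge to that of the free boundary.
\end{abstract}

\maketitle

\section{Main results}

This paper takes up a question left open by K. Wang in \cite{W}. It concerns the interfaces formed by solutions of
\begin{equation}\label{eq}
\Delta u_{i,\beta}=\beta u_{i,\beta}\sum_{j\neq i}u_{j,\beta}^2,\quad 1\leq i\leq N.
\end{equation}
Let $u_\beta$, $\beta\to+\infty$, be a uniformly bounded sequence of positive solutions in $B_1\subset\R^n$, where $n,N\geq2$. As in \cite{SZ}, the interface of $u_\beta$ is
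\[\Gamma_\beta:=\bigcup_{i<j}\Gamma_\beta^{ij},\qquad \Gamma_\beta^{ij}:=\{u_{i,\beta}=u_{j,\beta}=\max_l u_{l,\beta}\}.\]

The limit is described in \cite{TT}, \cite{STTZ} and \cite[Section 10]{DWZ}; see also \cite[Section 1]{SZ}. Along a subsequence, which we fix, $u_\beta\to u$ in $C_{loc}\cap H^1_{loc}$ and $\beta u_{i,\beta}^2u_{j,\beta}^2\to0$ in $L^1_{loc}$ for $i\neq j$. If $u\not\equiv0$, the free boundary $\{u=0\}$ is the union of the set $\Reg(u)$, where the Almgren frequency of $u$ at radius $0^+$ equals $1$, and the closed set $\Sing(u)$, where it exceeds $1$. The latter has Hausdorff dimension at most $n-2$. Near a point of $\Reg(u)$ exactly two components of $u$ are nontrivial, and their difference is harmonic with nonvanishing gradient.

Near $\Reg(u)$, Soave and Zilio \cite{SZ} proved that $\Gamma_\beta$ is uniformly Reifenberg flat. Wang \cite{W} proved that it is a uniformly Lipschitz graph, and conjectured uniform $C^{k,\alpha}$ bounds for every $k$. Our first result gives uniform bounds in the analytic class.

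\begin{thm}\label{thm1}
Let $0\in\Reg(u)$, with nontrivial components $u_1,u_2$ and with $\nabla(u_1-u_2)(0)$ in the $n$-th coordinate direction. There is an $r>0$ such that, for all large $\beta$,
\[\Gamma_\beta\cap B_r=\{u_{1,\beta}=u_{2,\beta}\}\cap B_r=\{x_n=h_\beta(x')\}\cap B_r,\]
where $h_\beta$ is holomorphic in $\{z\in\C^{n-1}:|z|<2r\}$. In this complex ball $h_\beta$ is uniformly bounded and converges uniformly to the function $h$ whose graph is the free boundary. In particular, with $C$ independent of $\beta$ and of the multi-index $\alpha$,
\[\sup_{|x'|<r}|\partial^\alpha h_\beta|\leq C^{|\alpha|+1}\alpha!.\]
\end{thm}

Our second result removes the flatness hypothesis. For $x\in\Gamma_\beta$, define the \emph{radius of analyticity} $\rho_\beta(x)$ as the supremum of those $r\leq1-|x|$ with the following property. Whenever $x\in\Gamma^{ij}_\beta$, there are orthonormal coordinates $y$ centered at $x$ in which
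\[\{u_{i,\beta}=u_{j,\beta}\}\cap B_r(x)=\{y_n=g(y')\}\cap B_r(x),\]
where $g$ extends holomorphically to $\{z\in\C^{n-1}:|z|<r\}$ with $|\nabla g|\leq1$. If there is no such $r$, put $\rho_\beta(x)=0$. The curvature of each of these sheets at $x$ is at most $C/\rho_\beta(x)$.

\begin{thm}\label{thm2}
Assume $u\not\equiv0$ and let $K\subset B_1$ be compact. There is a constant $C$ such that, for all large $\beta$ and all $r\in(0,1]$, the set $\{x\in\Gamma_\beta\cap K:\rho_\beta(x)\leq r\}$ can be covered by $Cr^{2-n}$ balls of radius $r$, and
\begin{equation}\label{weak}
\cH^{n-1}\big(\{x\in\Gamma_\beta\cap K:\rho_\beta(x)\leq r\}\big)\leq Cr.
\end{equation}
In particular, $\cH^{n-1}(\Gamma_\beta\cap K)\leq C$.
\end{thm}

Both exponents are optimal. Indeed, \cite{BTWW} provides an entire planar solution of quadratic growth whose interface is $\{x_1^2=x_2^2\}$. Its blow downs, regarded as functions on $\R^n$, satisfy $\rho_\beta(x)\leq|(x_1,x_2)|$.

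We record two consequences.

\begin{coro}\label{coro1}
In Theorem \ref{thm1}, after decreasing $r$, the set $\Gamma_\beta\cap B_r$ is exactly the nodal set of a harmonic function $w_\beta$ in $B_r$, and $w_\beta\to u_1-u_2$ uniformly.
\end{coro}

\begin{coro}\label{coro2}
If $u\not\equiv0$, then $\cH^{n-1}|_{\Gamma_\beta}\rightharpoonup\cH^{n-1}|_{\{u=0\}}$ as Radon measures in $B_1$.
\end{coro}

For Theorem \ref{thm1} we use a partial hodograph transform, in the spirit of \cite{KN}, adapted to the one dimensional solution. It turns \eqref{eq} into a uniformly coercive system whose coefficients are bounded functions of the normal variable alone, as in the theory of laminates \cite{CKV}. Tangential analyticity then follows by the parameter trick \cite{An,EPS}. We use the classification of entire solutions of linear growth \cite{W1,W2,ST}, but not the Lipschitz estimate of \cite{W}.

The proof of Theorem \ref{thm2} follows the scheme of Naber and Valtorta \cite{NV1}. This scheme was adapted to frequency functions in \cite{DMSV}, and Alper \cite{Al} used it to bound the singular set of optimal partitions, which corresponds to $\beta=\infty$. For finite $\beta$ it has to be stopped at a scale that varies from point to point. Below that scale we use the linear theory of \cite{NV2}.

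By \eqref{weak}, the curvature of $\Gamma_\beta$ is locally uniformly bounded in weak $L^1$. We do not know whether it is bounded in $L^1$, and we do not describe the shape of $\Gamma_\beta$ at the junctions.

\section{Proof of main results}

In this section a solution means a positive solution of \eqref{eq} for some $\beta>0$. We usually drop the index $\beta$. A constant is universal if it depends only on $n$ and $N$.

\subsection{Preliminaries}
Put $P:=\beta\sum_{i<j}u_i^2u_j^2$ and
\[H(x,r):=r^{1-n}\int_{\partial B_r(x)}|u|^2,\qquad \cN(x,r):=\frac{r^{2-n}}{H(x,r)}\int_{B_r(x)}\big(|\nabla u|^2+P\big).\]
The \emph{rescaling at $(x,r)$} is $H(x,r)^{-1/2}u(x+r\,\cdot)$. It is a solution with parameter
\[b(x,r):=\beta r^2H(x,r).\]
The Pohozaev identity gives the Almgren monotonicity formula (see \cite[Section 5]{BTWW}) in the following form. With $G:=r^{2-n}H^{-1}\int_{B_r(x)}P$,
\begin{equation}\label{alm}
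r\partial_r\cN=\frac{2r^{1-n}}{H}\int_{\partial B_r(x)}|(y-x)\cdot\nabla u-\cN u|^2+2(1+\cN)G,
\end{equation}
and $r\partial_r\log H=2\cN+2G$. Hence, for $s<r$,
\begin{equation}\label{doub}
1\leq H(x,r)/H(x,s)\leq e^{\cN(x,r)}(r/s)^{2\cN(x,r)}.
\end{equation}

By \cite{BLWZ,BTWW}, the system $U''=\beta UV^2$, $V''=\beta VU^2$ has a positive solution on $\R$, unique up to translation, scaling and reflection. We normalize it by $V(t)=U(-t)$, $U'>0$ and $U'(+\infty)=1$. It depends on $\beta$ through $U_\beta(t)=\beta^{-1/4}U_1(\beta^{1/4}t)$. Both $V$ and $V'$ decay exponentially at $+\infty$, and $U'^2+V'^2-\beta U^2V^2=1$. Set
\[W:=U-V,\qquad m:=\sqrt\beta\,(U+V).\]
Then
\begin{equation}\label{prof}
\begin{gathered}
1\leq W'\leq2,\qquad m\geq c\beta^{1/4},\qquad |m'|\leq\sqrt\beta,\\
\sqrt\beta\,UVm\leq C\beta^{1/4},\qquad |U'V'|\leq C\sqrt\beta\,UV.
\end{gathered}
\end{equation}
To see the last inequality, let $\beta=1$. The function $g=-V'/V$ solves $g'=g^2-U^2$. If $g-U>1$ somewhere, then $(g-U)'\geq(g-U)^2-1$ forces blow up. So $|V'|\leq(U+1)V\leq CUV$ for $t\geq0$, and symmetry covers $t\leq0$.

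A \emph{one dimensional solution with slope} $p\in\R^n\setminus\{0\}$ is a function of the form $|p|\,(U,V,0,\dots,0)(p\cdot x/|p|+t_0)$, where $(U,V)$ has parameter $\beta|p|^2$. It satisfies $|\nabla u|^2-P\equiv|p|^2$.

\begin{lem}\label{comp}
Let $u^k$ be solutions in $B_{R_k}$, $R_k\to\infty$, with $H(0,1)=1$ and $\cN(0,\cdot)\leq\Lambda$. Along a subsequence, $\beta_k\to\beta_\infty\in[0,\infty]$ and $u^k\to v\not\equiv0$ in $C_{loc}\cap H^1_{loc}$, and in $C^2_{loc}$ if $\beta_\infty<\infty$. The frequencies converge locally uniformly to the frequency $\cN_v$ of $v$, in which $P=0$ if $\beta_\infty=\infty$. Moreover:
\begin{enumerate}
\item[(i)] If $\cN_v(x,\cdot)\equiv E>0$, then $v$ is homogeneous of degree $E$ about $x$, and $\beta_\infty=\infty$.
\item[(ii)] Suppose $0$ lies on the interface of each $u^k$, $\beta_\infty>0$ and $\cN_v(0,\cdot)\leq1$. Then, after relabeling, $v$ is a one dimensional solution if $\beta_\infty<\infty$, and $v=((p\cdot x)^+,(p\cdot x)^-,0,\dots,0)$ if $\beta_\infty=\infty$.
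\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{doub} and subharmonicity, $u^k$ is locally bounded. The convergence follows from elliptic estimates or from the results recalled in Section 1. In (i), homogeneity follows by integrating \eqref{alm} and passing to the limit. Then $v(x)=0$, which the strong maximum principle forbids if $\beta_\infty<\infty$.

In (ii), $\max_iv_i(0)$ is attained by two indices. If $\beta_\infty<\infty$, then $v$ has at least two nontrivial components, and it grows at most linearly by \eqref{doub}. By the theorem of Soave and Terracini \cite{ST}, which extends \cite{W1,W2}, such a solution has exactly two nontrivial components and depends on one variable. If $\beta_\infty=\infty$, then $v(0)=0$, so $\cN_v(0,\cdot)\equiv1$ and $0\in\Reg(v)$. The conclusion follows from (i).
\end{proof}

\subsection{Analyticity of flat interfaces}
Given a solution $u$, define functions $t$ and $\sigma=(\sigma_2,\dots,\sigma_N)$ by
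\[W(t)=u_1-u_2,\qquad u=(U(t)+\sigma_2,\ V(t)+\sigma_2,\ \sigma_3,\dots,\sigma_N).\]
We measure the deviation from a one dimensional solution by
\[\cE(x):=|\nabla t-e_n|+|\nabla\sigma|+m(t)|\sigma|.\]
The key estimate is the following.

\begin{prop}\label{key}
There are universal constants $\delta_0,c,C>0$ with the following property. Let $u$ be a solution in $B_{10}$ with $\beta\geq1$, $0\in\Gamma$ and $\cE\leq\delta_0$. Put $\varepsilon:=\|\cE\|_{L^2(B_{10})}$. Then $\sup_{B_1}\cE\leq C\varepsilon$. In $B_1$ we have $u_j<\max\{u_1,u_2\}$ for $j\geq3$, and $\Gamma=\{u_1=u_2\}$ is a graph $\{x_n=h(x')\}$. The function $h$ extends holomorphically to $\{z\in\C^{n-1}:|z|<c\}$, where $|h|\leq C\varepsilon$.
\end{prop}

We first change variables. By \eqref{prof}, $|\sigma|\leq C\delta_0\beta^{-1/4}<U(0)/2$. This gives the assertion on $u_j$, and shows that $\Gamma=\{t=0\}$. Write $Q_r:=B_r^{n-1}\times(-r,r)$. The map $x\mapsto y=(x',t(x))$ is a diffeomorphism of $B_{10}$ onto a neighborhood of $\overline{Q_4}$. Write its inverse as
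\[x=(y',\,t+\zeta(y',t)),\]
so that $h=\zeta(\cdot,0)$ and $\zeta(0)=0$. Regard $\sigma$ as a function of $y=(y',t)$ and put
\[\Phi:=(\zeta,\sigma),\qquad Z=\cD\Phi:=(\nabla\zeta,\nabla\sigma,m\sigma).\]
By the chain rule, $|Z|$ and $\cE$ are pointwise comparable.

In these variables the energy $\int(|\nabla u|^2+P)\,dx$ becomes $\int F(t,\cD\Phi)\,dy$, where
\[F=(1+\zeta_t)\Big(\Big|\nabla'\tilde u-\frac{\tilde u_t\otimes\nabla'\zeta}{1+\zeta_t}\Big|^2+\beta\sum_{i<j}\tilde u_i^2\tilde u_j^2\Big)+\frac{|\tilde u_t|^2}{1+\zeta_t}\]
and $\tilde u=(U+\sigma_2,V+\sigma_2,\sigma_3,\dots,\sigma_N)$. Each $\sqrt\beta\,\tilde u_i\tilde u_j$ is a polynomial in $m\sigma$ with coefficients among $1$, $\sqrt\beta UV$, $\sqrt\beta U/m$, $\sqrt\beta V/m$ and $\sqrt\beta/m^2$. These are bounded by \eqref{prof}. Hence $F(t,\cdot)$ \emph{is holomorphic in the polydisc of radius $1/2$, and bounded there independently of $t$ and $\beta$.}

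Let $A(t):=F_{ZZ}(t,0)$ and $\cR(Z):=F_Z(t,Z)-F_Z(t,0)-A(t)Z$. We write $\cD^*f=0$ if $\int f\cdot\cD\psi=0$ for all test functions $\psi$. Compactly supported variations of $\Phi$ produce compactly supported variations of $u$. Thus both $\Phi$ and $0$ are critical points, and
\begin{equation}\label{EL}
\cD^*\big(AZ+\cR(Z)\big)=0\quad\mbox{in }Q_4.
\end{equation}

Let $I:=(-4,4)$. Split $Z$ into $Z'=\nabla'\Phi$ and $Z_0=(\zeta_t,\sigma_t,m\sigma)$.

\begin{lem}\label{coer}
The matrix $A$ splits accordingly as $A'\oplus A_0$. Both $A'$ and the $(\zeta_t,\sigma_t)$ block of $A_0$ are uniformly positive definite. Moreover,
\[\int_IA_0Z_0\cdot Z_0\geq c\int_I|Z_0|^2\]
whenever $Z_0=(\xi,\sigma_t,m\sigma)$ with $\xi\in L^2(I)$ and $\sigma\in H^1_0(I)$. The constants are universal.
\end{lem}
\begin{proof}
Write $s=\sigma_2$. Expanding $F$ gives
\begin{align*}
\tfrac12AZ\cdot Z={}&|\nabla s-U'\nabla\zeta|^2+|\nabla s-V'\nabla\zeta|^2+(m^2+2\beta UV)s^2\\
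&+2\sqrt\beta\,UVm\,s\zeta_t+\sum_{j\geq3}\big(|\nabla\sigma_j|^2+\beta(U^2+V^2)\sigma_j^2\big).
\end{align*}
Since $U'-V'\geq1$, the first two assertions follow. By \eqref{prof} and the Cauchy inequality we also get
\begin{equation}\label{gard}
A_0Z_0\cdot Z_0\geq c|Z_0|^2-C\sqrt\beta\,s^2.
\end{equation}
Next we use the stability of $(U,V)$, in the manner of \cite{BLWZ}. Since $U'''=\beta(V^2U'+2UVV')$ and $V'''=\beta(U^2V'+2UVU')$, the part of $\frac12A_0Z_0\cdot Z_0$ involving $\xi$ and $s$ equals
\begin{multline*}
\Big(s_t-U'\xi-\frac{U''}{U'}s\Big)^2+\Big(s_t-V'\xi-\frac{V''}{V'}s\Big)^2\\
+\frac{2\beta UV\,W'^2}{|U'V'|}s^2+\partial_t\Big[\Big(\frac{U''}{U'}+\frac{V''}{V'}\Big)s^2\Big].
\end{multline*}
By \eqref{prof}, this gives $\int_IA_0Z_0\cdot Z_0\geq c\sqrt\beta\int_Is^2$. Add a large multiple of this inequality to the integral of \eqref{gard}.
\end{proof}

Let $\Omega:=\R^{n-1}\times I$. For functions on $\Omega$, possibly complex valued, put
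\[\|f\|_*:=\sum_{|\alpha|\leq n+1}\|\partial^\alpha_{y'}f\|_{L^2(\Omega)},\qquad \|f\|_\cA:=\|f\|_{L^\infty(\Omega)}+\|f\|_*.\]
By Moser's product inequality on each slice $\{t=\mbox{const}\}$, the resulting space $\cA$ is a Banach algebra. Bounded functions of $t$ act boundedly on it by multiplication.

\begin{lem}\label{lin}
Let $\beta\geq1$. For $f\in\cA$ there is a unique $\Psi\in H^1_0(\Omega)$ with $\cD^*(A\cD\Psi-f)=0$. The operator $\mathcal Sf:=\cD\Psi$ is bounded on $\cA$ by a universal constant.
\end{lem}
\begin{proof}
We may assume that $f$ is real and $\|f\|_\cA\leq1$. Lemma \ref{coer}, the Lax--Milgram theorem and difference quotients in $y'$ give existence, uniqueness and $\|\cD\Psi\|_*\leq C$. For the $L^\infty$ bound we may mollify in $y'$, and then fix $y'$. By the Sobolev inequality, $\cD\Psi$, $\nabla'\cD\Psi$ and $\nabla'f$ are bounded in $L^2(\{y'\}\times I)$. Integrating in $t$ gives $|\nabla'\Psi|\leq C$.

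In this proof write $\Psi=(\zeta,\sigma)$ and $Z_0=(\zeta_t,\sigma_t,m\sigma)$. The tangential divergence in the equation is bounded in $L^2(I)$, so it is the $t$-derivative of a bounded function. Hence there is a $g$ with $|g|\leq C$ such that $(J_1,J_2,J_3):=A_0Z_0-g$ satisfies
\[\partial_tJ_1=0,\qquad\partial_tJ_2=mJ_3\qquad\mbox{in }I.\]
The constant $J_1$ is bounded, because $Z_0$ is bounded in $L^2(I)$. Absorbing it into $g$, we assume $J_1=0$.

Fix $t_0\in I$, and let $\theta(t):=\int_{t_0}^tm$ and $\varphi:=e^{-\kappa|\theta|}$. By \eqref{prof}, $|d(m^2)/d\theta|\leq C\min m^2$. So $m(t)/m(t_0)$ and its inverse are at most $C(1+|\theta|)^{1/2}$. Let $\Xi:=(0,\varphi'\sigma,0)$, so that $|\Xi|\leq\kappa\varphi|Z_0|$. Testing with $(\varphi^2\zeta_t,(\varphi^2\sigma)_t,m\varphi^2\sigma)$ gives
\[\int_IA_0(\varphi Z_0+\Xi)\cdot(\varphi Z_0+\Xi)=\int_Ig\cdot(\varphi^2Z_0+2\varphi\Xi)+\int_IA_0\Xi\cdot\Xi.\]
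Lemma \ref{coer} applies to $\varphi Z_0+\Xi$. For a small universal $\kappa$ we obtain
\[\int_I\varphi^2|Z_0|^2\leq C\int_I\varphi^2\leq C/m(t_0).\]
The interval $I_0:=I\cap\{|\theta|\leq1\}$ has length comparable to $1/m(t_0)$, so the mean of $|Z_0|^2$ over $I_0$ is bounded. Therefore $m(t_0)\sigma$ and $J_2$ have bounded mean and bounded oscillation on $I_0$. Now $J_1$, $J_2$ and $m\sigma$ are bounded on $I_0$. Inverting the $(\zeta_t,\sigma_t)$ block of $A_0$ gives $|Z_0|\leq C$ there.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
{\bf Step 1.} Let $E_k(r):=\sum_{|\alpha|\leq k}\|\partial_{y'}^\alpha Z\|_{L^2(Q_r)}$. Take $1\leq|\alpha|\leq k\leq n+1$ and $3\leq r<r'\leq4$. Since $\cR$ vanishes to second order at $0$, Moser's inequality on each slice gives
\[\|\partial_{y'}^\alpha\cR(Z)\|_{L^2(Q_{r'})}\leq C\delta_0E_k(r').\]
Let $\Psi=\partial^\alpha_{y'}\Phi$, let $\phi$ be a cutoff between $Q_r$ and $Q_{r'}$, and put $\Xi:=\cD(\phi\Psi)-\phi\cD\Psi$. Differentiating \eqref{EL} and testing with $\phi^2\Psi$, we get
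\[\int A\cD(\phi\Psi)\cdot\cD(\phi\Psi)=\int A\Xi\cdot\Xi-\int\phi\,\partial^\alpha_{y'}\cR(Z)\cdot\big(\cD(\phi\Psi)+\Xi\big).\]
Since $|\Xi|\leq|\nabla\phi||\Psi|$, Lemma \ref{coer} yields
\[E_k(r)\leq C\delta_0E_k(r')+C(r'-r)^{-1}E_{k-1}(r').\]
For small $\delta_0$, the standard iteration lemma removes the first term on the right. By induction on $k$, $E_{n+1}(3)\leq C\varepsilon$.

{\bf Step 2.} By the Sobolev inequality, $\int_{-3}^3\sup_{|y'|<3}|Z|^2dt\leq C\varepsilon^2$. Since $\zeta(0)=0$ and $m\geq c$, this implies $|\Phi|\leq C\varepsilon$ in $Q_3$. Take $\phi\in C_c^\infty(Q_3)$ equal to $1$ in $Q_2$, and put $\bar\Phi:=\phi\Phi$ and $\bar Z:=\cD\bar\Phi$. Then $\Xi:=\bar Z-\phi Z$ satisfies $\|\Xi\|_\cA\leq C\varepsilon$. Testing \eqref{EL} with $\phi\psi$ gives
\[\int\big(A\bar Z-A\Xi+\phi\cR(Z)\big)\cdot\cD\psi=\int g\cdot\psi,\]
where $g$ is bilinear in $\nabla\phi$ and $AZ+\cR(Z)$. Thus $\|g\|_*\leq C\varepsilon$, and $g$ is the $t$-derivative of $\int_{-4}^tg$, whose norm in $\cA$ is at most $C\varepsilon$. By Lemma \ref{lin}, $\|\bar Z\|_\cA\leq C\varepsilon+C\delta_0\|\phi Z\|_{L^\infty}$. Absorbing the last term, we obtain
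\begin{equation}\label{small}
\|\bar Z\|_\cA\leq C\varepsilon\leq C\delta_0.
\end{equation}
In particular, $\sup_{B_1}\cE\leq C\varepsilon$.

{\bf Step 3.} Take $\chi\in C_c^\infty(Q_2)$ equal to $1$ in $Q_1$. For small $a\in\R^{n-1}$ let
\[T_a(y):=(y'+\chi(y)a,\,t),\qquad Z_a:=\cD(\bar\Phi\circ T_a).\]
The diffeomorphism $T_a$ preserves $t$. Hence $\|Z_a\|_\cA\leq C\varepsilon$ and $\bar Z\circ T_a=M_aZ_a$, where $M_a(y)$ multiplies gradients by $(DT_a)^{-1}$ and fixes the entry $m\sigma$. Put
\[\mathcal G_a(Y):=(\det DT_a)\,M_a^T\big(AM_aY+\cR(M_aY)\big).\]
In $Q_2$ we have $\cD^*\mathcal G_0(\bar Z)=0$ by \eqref{EL}, and $\cD^*\mathcal G_a(Z_a)=0$ by a change of variables. Outside the support of $\chi$, $\mathcal G_a(Z_a)=\mathcal G_0(\bar Z)$. Thus $\cD^*(\mathcal G_a(Z_a)-\mathcal G_0(\bar Z))=0$ in $\Omega$. In other words, $Z_a$ is a fixed point of
\[Y\mapsto\mathcal S\big[\mathcal G_0(\bar Z)+AY-\mathcal G_a(Y)\big].\]

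Expanding $\cR$ in its power series, we see that this map is holomorphic in $(a,Y)$ in a universal neighborhood of $0$ in $\C^{n-1}\times\cA$. Its derivative in $Y$ has norm at most $C(|a|+\|Y\|_\cA)$. By \eqref{small}, its value at $Y=0$ has norm at most $C\varepsilon$. So for small universal $c$ and $\delta_0$, it is a contraction of $\{\|Y\|_\cA\leq c\}$ for all complex $|a|<c$. The fixed point is holomorphic in $a$ and has norm at most $C\varepsilon$. By uniqueness it equals $Z_a$ for real $a$.

Finally, $h(a)=\zeta(T_a(0))$ is the integral of the $\zeta_t$ entry of $Z_a$ over $\{0\}\times(-4,0)$. By the Sobolev inequality this is a bounded linear functional on $\cA$, which gives the required extension.
\end{proof}

It remains to verify the hypothesis $\cE\leq\delta_0$. For $p\neq0$, let $\cE(x;p)$ be the quantity $\cE$ of the solution $u/|p|$, which has parameter $\beta|p|^2$, with $p/|p|$ in place of $e_n$.

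Given a ball $B_s(x)$, relabel the components so that $u_1,u_2$ have the two largest $L^2$ norms on it. Let $p(x,s)$ be the vector whose direction is that of the mean of $\nabla(u_1-u_2)$ over this ball, and whose squared length is the mean of $|\nabla u|^2-P$. Put
\[\cF(x,s):=\sup_{B_s(x)}\cE(\,\cdot\,;p(x,s)),\]
with $\cF=\infty$ if this does not define a nonzero vector. The quantity $\cF$ is invariant under rescalings, rotations and the exchange of $u_1$ and $u_2$. For a one dimensional solution, $p(x,s)$ is its slope and $\cF\equiv0$.

\begin{prop}\label{flat}
Let $u^k$ be solutions in $B_{R_k}$, with $R_k,\beta_k\to\infty$, converging locally uniformly to $(x_n^+,x_n^-,0,\dots,0)$. Then $\cE\to0$ locally uniformly.
\end{prop}
\begin{proof}
By scaling it suffices to consider $B_1$. Let $\Gamma_k$ be the interface of $u^k$.

{\bf Claim 1.} For points $z_k$ and vectors $p_k\to e_n$, the condition $\cE(z_k;p_k)\to0$ does not depend on the choice of $p_k$.

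We may assume that $\beta_k^{1/4}(u^k_1-u^k_2)(z_k)$ has a limit in $[-\infty,\infty]$. If the limit is finite, the condition says that $(\beta_k^{1/4}u^k,\nabla u^k)(z_k)$ converges to the corresponding value and gradient of $(U_1,V_1,0,\dots,0)(x_n)$. If the limit is $+\infty$, then by the decay of $V$ and $V'$ the condition says that, at $z_k$,
\begin{equation}\label{outer}
\nabla u_1^k\to e_n,\qquad|\nabla u^k_j|+\sqrt{\beta_k}\,u^k_1u^k_j\to0\quad(j\geq2).
\end{equation}
The case $-\infty$ is symmetric. None of these statements involves $p_k$.

{\bf Claim 2.} Suppose in addition that $\cF(y,1/2)\leq\delta_0$ for all $y\in\Gamma_k\cap B_2$. Then $\sup_{B_1}\cE(\cdot;q_k)\to0$ for any $q_k\to e_n$.

Let $z_k\in B_1$ and $z_k\to z$. If $z\cdot e_n>0$, then near $z$ we have $\Delta u^k_j\geq c\beta_ku^k_j$ for $j\geq2$. So $u_j^k\leq Ce^{-c\sqrt{\beta_k}}$, and \eqref{outer} follows from gradient estimates. The case $z\cdot e_n<0$ is symmetric.

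If $z\cdot e_n=0$, there are $y_k\in\Gamma_k$ with $y_k\to z$, because the largest component changes along short vertical segments through $z$. By the convergence recalled in Section 1, $p_k:=p(y_k,1/2)\to e_n$. On $B_{1/2}(y_k)$ the function $\cE(\cdot;p_k)$ is at most $\delta_0$. It tends to $0$ almost everywhere by the previous case, hence in $L^2$. Proposition \ref{key}, after scaling and rotation, gives $\cE(z_k;p_k)\to0$. Now apply Claim 1.

{\bf Claim 3.} For large $k$, $\cF(x,s)\leq\delta_0$ whenever $x\in\Gamma_k$ and $|x|+4s\leq4$.

Suppose not. Starting from a pair that violates the claim and halving the radius as long as possible, we find a violating pair $(x_k,s_k)$ such that either $b(x_k,s_k)\leq1$, or no violating pair has radius $s_k/2$. The points $x_k$ approach $\{x_n=0\}$, so $\cN(x_k,R_k')\to1$ for some $R_k'\to\infty$. Hence rescalings at $x_k$ with radii at most $1$ have limits of frequency at most $1$.

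Suppose $b(x_k,s_k)$ is bounded along a subsequence. Rescale at the radius $r_k$ for which $b(x_k,r_k)=1$, and note that $s_k\leq Cr_k$. By Lemma \ref{comp}(ii) the rescalings converge in $C^2_{loc}$ to a one dimensional solution. So $\cF(x_k,s_k)\to0$, a contradiction.

If instead $b(x_k,s_k)\to\infty$, rescale at $(x_k,s_k)$. By Lemma \ref{comp}(ii), after relabeling, rotating and multiplying by a constant, the new sequence satisfies the hypotheses of the proposition. By the choice of $s_k$ it also satisfies the hypothesis of Claim 2. Again $\cF(x_k,s_k)\to0$, a contradiction.

Claims 2 and 3 together prove the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We may assume $\nabla(u_1-u_2)(0)=e_n$. There is a $\lambda>0$ such that $\cE\leq\delta_0$ in $B_\lambda$ for all large $\beta$. Otherwise, for $\lambda_k\to0$ we could choose violating parameters $\beta_k$ so large that $\lambda_k^{-1}u_{\beta_k}(\lambda_k\,\cdot)$ satisfies the hypotheses of Proposition \ref{flat}, which is a contradiction.

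Take $x_\beta\in\Gamma_\beta$ with $x_\beta\to0$, and apply Proposition \ref{key} to $(20/\lambda)u_\beta(x_\beta+\lambda x/20)$. It gives functions $h_\beta$ that are holomorphic and uniformly bounded in a fixed complex ball. Any limit of them vanishes at $0$ and has its real graph in $\{u=0\}$, so it equals $h$. Montel's theorem and the Cauchy estimates finish the proof.
\end{proof}

We will also need a scale invariant form of this result.

\begin{lem}\label{epsreg}
There is a universal $\delta\in(0,1)$ such that, if $x\in\Gamma$, $\cN(x,r)\leq1+\delta$ and $b(x,r)\geq1/\delta$, then $\rho(x)\geq\delta r$.
\end{lem}
\begin{proof}
Take counterexamples $(x_k,r_k)$ with $\delta_k\to0$. By \eqref{doub}, we can choose $R_k\to\infty$ so slowly that $\delta_kR_k\to0$ and $b(x_k,r_k/R_k)\to\infty$. Rescale at $(x_k,r_k/R_k)$. Lemma \ref{comp}(ii) and Propositions \ref{flat} and \ref{key} give $\rho(x_k)\geq cr_k/R_k$, a contradiction.
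\end{proof}

\subsection{Size of the non-flat part}
Fix this $\delta$. In the setting of Theorem \ref{thm2}, let $d:=n-2$ and $R_0:=\frac12\dist(K,\partial B_1)$. The limit $u$ vanishes on no ball. So there is a $\Lambda$ such that $\cN(x,R_0)\leq\Lambda$ for all $x\in K$ and all large $\beta$. For the same reason, the radius $r_\beta(x)$ defined by
\[b(x,r_\beta(x))=1/\delta\]
tends to $0$ uniformly on $K$. From now on, constants may also depend on $\Lambda$.

\begin{lem}\label{best}
There are $L\geq16$ and $C$ with the following property. Put $\omega(x,s):=\cN(x,Ls)-\cN(x,s/L)$. Let $Ls\leq R_0$, and let $\mu$ be a finitely supported measure on $K\cap B_s(x_0)$ with $\cN(\cdot,s)\geq1+\delta$ on its support. Then
\[\inf_\Pi\int\dist(x,\Pi)^2d\mu\leq Cs^2\int\omega(x,s)\,d\mu,\]
where $\Pi$ runs over affine $d$-planes.
\end{lem}
\begin{proof}
This is trivial if $\omega(\cdot,s)\geq1/L$ on the support. Otherwise we rescale at a point of the support, so that $s=1$, $H(0,1)=1$, $\omega(0,1)<1/L$, and $\mu$ is supported in $B_2$. Let $O:=B_4\setminus B_3$. If $L$ is large, then for all orthonormal $\nu_1,\dots,\nu_{n-1}$,
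\begin{equation}\label{nondeg}
\sum_{i=1}^{n-1}\min_{a\in\R}\int_O|\partial_{\nu_i}u-au|^2\geq1/L.
\end{equation}
Indeed, if not, let $L\to\infty$. Lemma \ref{comp}(i) gives a limit $v$, homogeneous of degree at least $1+\delta$, with $\partial_{\nu_i}v=a_iv$ in $O$. The two sides have different homogeneities, so both vanish. Then $\Sing(v)$ contains a hyperplane, which is impossible.

Let $f_x(y):=(y-x)\cdot\nabla u(y)-\cN(x,1)u(y)$. We have $|u|\leq C$ in $B_8$, and $O\subset B_6(x)\setminus B_1(x)$ for $x\in B_2$. So \eqref{alm} gives $\int_O|f_x|^2\leq C\omega(x,1)$ on the support of $\mu$.

Let $\bar x$ be the barycenter of $\mu$. Let $\lambda_1\geq\dots\geq\lambda_n$ and $\nu_1,\dots,\nu_n$ be the eigenvalues and orthonormal eigenvectors of $\int(x-\bar x)\otimes(x-\bar x)\,d\mu$. Then, for some constants $a_i$,
\[\int\big((x-\bar x)\cdot\nu_i\big)f_x\,d\mu(x)=-\lambda_i\partial_{\nu_i}u+a_iu.\]
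By the Cauchy inequality, $\lambda_i\min_a\int_O|\partial_{\nu_i}u-au|^2\leq C\int\omega\,d\mu$. Summing over $i\leq n-1$ and using \eqref{nondeg} gives $\lambda_{n-1}\leq C\int\omega\,d\mu$. The infimum in the statement equals $\lambda_{n-1}+\lambda_n$.
\end{proof}

We recall the discrete Reifenberg theorem \cite[Theorem 3.4]{NV1}, for $d\geq1$. There are dimensional constants $c_0,C_0$ with the following property. Let $B_{s_x}(x)$ be disjoint balls with $x\in B_R(x_0)$ and $s_x\leq R$. Let $\mu$ be the measure with mass $s_x^d$ at each center $x$, and let
\[D(y,s):=s^{-d-2}\inf_\Pi\int_{B_s(y)}\dist(\cdot,\Pi)^2d\mu.\]
If $\int_{B_r(z)}\int_0^rD(y,s)\frac{ds}{s}d\mu(y)\leq c_0r^d$ for all $B_r(z)\subset B_{2R}(x_0)$, then $\sum s_x^d\leq C_0R^d$.

\begin{lem}\label{reif}
There is a $\tau>0$ with the following property. Let $\{B_{s_x}(x)\}_{x\in S}$ be a finite disjoint family with $S\subset K\cap B_R(x_0)$ and $s_x\leq R\leq R_0/(2L)$. Suppose
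\[\cN(x,s_x/L)\geq\max\{1+\delta,\ \cN(x,2LR)-\tau\}\quad\mbox{for all }x\in S.\]
Then $\sum s_x^d\leq C_0R^d$.
\end{lem}
\begin{proof}
If $d=0$, apply Lemma \ref{best} to two points of $S$ with unit masses, with $s$ their distance. For small $\tau$ this is a contradiction, so we may take $C_0=1$.

If $d\geq1$, we use induction on the cardinality of $S$. The hypotheses pass to $S\setminus\{x\}$. For $s\leq R$ they also pass to $(S\setminus\{x\})\cap B_s(x)$, with $s$ in place of $R$. Therefore
\begin{equation}\label{ahl}
\mu(B_s(x))\leq(C_0+1)s^d\quad\mbox{for }x\in S,\ s\geq s_x.
\end{equation}
Let $y\in S$ and $s\leq2R$. Then $D(y,s)=0$ unless $B_s(y)$ contains two points of $S$. In that case $s_x\leq s$ for all $x\in S\cap B_s(y)$. So Lemma \ref{best} gives
\[D(y,s)\leq Cs^{-d}\int_{B_s(y)\cap\{s_x\leq s\}}\omega(x,s)\,d\mu(x).\]
By monotonicity, $\int_{s_x}^{2R}\omega(x,s)\frac{ds}s\leq2\tau\log L$. The Fubini theorem and two applications of \eqref{ahl} now give, for $r\leq2R$,
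\[\int_{B_r(z)}\int_0^rD(y,s)\frac{ds}sd\mu(y)\leq C\tau\,\mu\big(B_{2r}(z)\cap\{s_x\leq r\}\big)\leq C\tau r^d.\]
Choose $\tau$ with $C\tau\leq c_0$.
\end{proof}

Call a finite disjoint family $\{B_{r_x}(x)\}_{x\in S}$, with $S\subset K$ and $r_x\leq R_0$, \emph{admissible} if
\begin{itemize}
\item $\cN(x,r_x)\geq1+\delta$ for all $x\in S$, and
\item either all the radii are equal, or $r_x=r_\beta(x)$ for all $x\in S$.
\end{itemize}
Given $E\leq\Lambda$ and $\eta>0$, we associate with such a family the sets
\[Y_s:=\{x\in S:\ r_x\leq\eta s,\ \cN(x,\eta s)>E-\eta\},\]
which increase with $s$.

\begin{lem}\label{split}
Given $\gamma>0$, the following holds for all sufficiently small $\eta$. Let the family be admissible, $s\leq\eta R_0$, and $\cN(\cdot,s/\eta)\leq E$ on $S$. Let $z\in S$ and suppose $Y:=Y_s\cap B_{3s}(z)\neq\emptyset$. Then $r_z\leq\gamma s$, and at least one of the following holds:
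\begin{enumerate}
\item[(a)] $\cN(z,\gamma s)\geq E-\gamma$;
\item[(b)] $d\geq1$ and $Y$ lies within distance $\gamma s$ of an affine $(d-1)$-plane.
\end{enumerate}
\end{lem}
\begin{proof}
Take counterexamples with $\eta\to0$ and rescale at $(z,s)$. Along a subsequence the solutions converge to some $v$, $E\to E_\infty\geq1+\delta$, and $Y\to Y_\infty$ in the Hausdorff distance. By Lemma \ref{comp}(i), $b(z,s)\to\infty$ and $v$ is homogeneous of degree $E_\infty$ about each point of $Y_\infty$. By Euler's identity, $v$ is invariant along the affine span $\Pi$ of $Y_\infty$. Thus $\Pi\subset\Sing(v)$ and $\dim\Pi\leq d$.

We have $r_z/s\to0$. This is clear if the radii are equal. Otherwise it follows from $b(z,r_z)=1/\delta$, $b(z,s)\to\infty$ and \eqref{doub}. Hence $\cN_v(0,\cdot)\geq1+\delta$, so $0\in\Sing(v)$.

If $\dim\Pi<d$, then (b) eventually holds. If $\dim\Pi=d$, then $0\in\Pi$, since otherwise $\Sing(v)$ would contain a half hyperplane. So $\cN_v(0,\cdot)\equiv E_\infty$, and (a) eventually holds. Both cases are contradictions.
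\end{proof}

\begin{prop}\label{pack}
Every admissible family satisfies $\sum r_x^d\leq C(n,N,\Lambda,R_0)$.
\end{prop}
\begin{proof}
Let $\gamma\leq\min\{\tau,1/(8L)\}$ be fixed below. Then take $\eta\leq\min\{\tau,1/(2L)\}$ as in Lemma \ref{split}. Consider the following statement.

\smallskip
$(P_E)$ There is a $C(E)$ such that $\sum r_x^d\leq C(E)R^d$ for every admissible family with $S\subset B_R(x_0)$, $r_x\leq R\leq\eta R_0/2$ and $\cN(\cdot,2R/\eta)\leq E$ on $S$.
\smallskip

It is trivial for $E<1+\delta$. The proposition follows from $(P_\Lambda)$ by covering $K$, since only boundedly many disjoint balls have radius above $\eta R_0/2$. So it suffices to deduce $(P_E)$ from $(P_{E-\eta})$.

Given a family as in $(P_E)$, define
\[\lambda(x):=\inf\big(\{s\in(0,R]:\dist(x,Y_s)\leq s\}\cup\{R\}\big).\]
This function is positive and $1$-Lipschitz. Selecting points in decreasing order of $\lambda$, we find $S'\subset S$ such that the balls $B_{\lambda(z)/4}(z)$, $z\in S'$, are disjoint and the balls $B_{\lambda(z)/2}(z)$ cover $S$.

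{\bf Claim.} $\sum_{z\in S'}\lambda(z)^d\leq CR^d$.

Only boundedly many $z\in S'$ have $\lambda(z)=R$. For the others put $s_z:=2\lambda(z)$, and choose $y_z\in Y_{s_z}$ with $|y_z-z|\leq s_z$. Lemma \ref{split} applies to $(z,s_z)$. The balls $B_{s_z/8}(z)$ for which (a) holds satisfy the hypotheses of Lemma \ref{reif}, so they contribute at most $CR^d$.

Let $S''$ consist of the remaining points, which satisfy (b). Consider the finite number
\[M:=\sup_{x\in\R^n,\ 0<r\leq2R}\ r^{-d}\sum_{z\in S'',\ y_z\in B_r(x),\ s_z\leq r}s_z^d.\]
Fix $(x,r)$. Among the balls $B_{s_z}(y_z)$ occurring in this sum, select disjoint ones $B_{s_l}(y_l)$, coming from points $z_l$, such that each $z$ has an index $l$ with $s_z\leq s_l$ and $|y_z-y_l|<2s_l$. Since $y_l\in Y_{s_l}$, Lemma \ref{reif} gives $\sum s_l^d\leq C_0r^d$.

Now fix $l$. By disjointness, at most $C(n)\gamma^{-n}$ of the corresponding points $z$ have $s_z>\gamma s_l$. For the others, $y_z$ lies in $Y_{s_l}\cap B_{3s_l}(z_l)$. By (b), this set is covered by $C(n)\gamma^{1-d}$ balls of radius $\gamma s_l$, and each of them contributes at most $M(\gamma s_l)^d$. Hence
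\[M\leq C_0C(n)\big(\gamma^{-n}+\gamma M\big).\]
Fix $\gamma$ so that $C_0C(n)\gamma\leq1/2$. Then $M\leq C$, and the Claim follows.

Let $z\in S'$ and $x\in S\cap B_{\lambda(z)/2}(z)$. Then $\lambda(z)/2<\lambda(x)<2\lambda(z)$, so $x\notin Y_{\lambda(z)/2}$. Also $r_x\leq\lambda(x)$. This holds by assumption if $\lambda(x)=R$, and by Lemma \ref{split} applied to $(x,2\lambda(x))$ otherwise.

Put $R':=\eta^2\lambda(z)/4$. Only boundedly many of these points $x$ have $r_x>R'$, and they contribute at most $C\lambda(z)^d$. The others satisfy $\cN(x,2R'/\eta)\leq E-\eta$, because $x\notin Y_{\lambda(z)/2}$. Cover them by boundedly many balls of radius $R'$ and apply $(P_{E-\eta})$. They also contribute at most $C\lambda(z)^d$. Summing over $z$ and using the Claim gives $(P_E)$.
\end{proof}

The next lemma treats the scales below $r_\beta(x)$.

\begin{lem}\label{inner}
There is a $C$ such that, if $x\in K$ and $0<r\leq r_\beta(x)\leq R_0/C$, then $\{\rho\leq r\}\cap\Gamma\cap B_{5r_\beta(x)}(x)$ can be covered by $C(r_\beta(x)/r)^d$ balls of radius $r$.
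\end{lem}
\begin{proof}
It suffices to find a uniform bound along a subsequence of any sequence of solutions and points with $r_\beta(x)/R_0\to0$. By Lemma \ref{comp}, we may assume that the rescalings $v^k$ at $(x,r_\beta(x))$ converge in $C^2_{loc}$ to an entire solution $v\not\equiv0$ with parameter $1/\delta$, some of whose components may vanish. By interior analytic estimates \cite[Chapter 6]{M}, the $v^k$ are locally uniformly analytic.

Fix a pair $(i,j)$ such that $\Gamma^{ij}\cap B_5\neq\emptyset$ along the subsequence. Then $v_i>0$. Moreover $v_i\not\equiv v_j$, since otherwise $\Delta v_i\geq v_i^3/\delta$ in $\R^n$, contrary to the Keller--Osserman theorem. The function $w:=v_i^k-v_j^k$ solves the linear equation
\[\Delta w=\delta^{-1}\Big(\sum_{l\neq i,j}(v_l^k)^2-v^k_iv^k_j\Big)w,\]
and converges to a nonzero analytic solution of the limit equation. So its frequency is uniformly bounded on balls of a fixed small radius centered in $B_6$.

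For equations with bounded potential and solutions of bounded frequency, \cite[Theorem 1.1]{NV2} gives $c,C>0$ such that, for small $s$, the $s$-neighborhood of
\[\Big\{y\in B_5:\ w(y)=0,\ s^2|\nabla w(y)|^2<cs^{1-n}\int_{\partial B_{2s}(y)}w^2\Big\}\]
has volume at most $Cs^2$. This set is therefore covered by $Cs^{-d}$ balls of radius $s$.

At any other zero $y\in B_5$ of $w$, the analytic estimates for the linear equation extend $w$ to a complex ball of radius $cs$ about $y$, with $|w|\leq Cs|\nabla w(y)|$ there. By the holomorphic implicit function theorem, $\{w=0\}$ is a graph as in the definition of $\rho(y)$, with radius $c's$. Take $s=2r/(c'r_\beta(x))$ and sum over the pairs $(i,j)$. If this $s$ is not small, the lemma is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
For the covering estimate we may assume $2r/\delta\leq R_0$. Let $X:=\{x\in\Gamma_\beta\cap K:\rho_\beta(x)\leq r\}$, and put
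\[r_x:=\max\{2r/\delta,\ r_\beta(x)\}.\]
By Lemma \ref{epsreg}, $\cN(x,r_x)>1+\delta$ on $X$. Split $X$ into $X_1:=\{r_x=2r/\delta\}$ and $X_2:=X\setminus X_1$. For each part, the Vitali lemma gives finitely many disjoint balls $B_{r_x}(x)$ whose fivefold enlargements cover it. Both families are admissible, so $\sum r_x^d\leq C$ by Proposition \ref{pack}. Hence $X_1$ is covered by $Cr^{-d}$ balls of radius $r$. By Lemma \ref{inner}, $X_2$ is covered by $C\sum(r_x/r)^d\leq Cr^{-d}$ such balls.

It follows that $\{\rho_\beta=0\}\cap K$ is $\cH^{n-1}$-null. It also follows that $\{s/2<\rho_\beta\leq s\}\cap\Gamma^{ij}_\beta\cap K$ is covered by $Cs^{2-n}$ balls of radius $s/2$ centered on this set. In each of them $\Gamma^{ij}_\beta$ lies on a $1$-Lipschitz graph, so the set has measure at most $Cs$. Summing over $s=2^{-l}r$, $l\geq0$, and over $(i,j)$ gives \eqref{weak}. The area bound is the case $r=1$.
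\end{proof}

We end with the proofs of the corollaries.

\begin{proof}[Proof of Corollary \ref{coro1}]
Solve $\Delta w_\beta=0$ with Cauchy data $w_\beta=0$ and $\partial_nw_\beta=\partial_n(u_1-u_2)$ on the graph of $h_\beta$. By Theorem \ref{thm1}, the hypersurface and the data have majorants independent of $\beta$. So the Cauchy--Kovalevskaya theorem gives solutions that are holomorphic and uniformly bounded in a fixed complex neighborhood of $0$. By Montel's theorem and uniqueness for the Cauchy problem, $w_\beta\to u_1-u_2$ in a smaller one. Thus $\partial_nw_\beta\neq0$ in a fixed neighborhood of $0$, where the nodal set of $w_\beta$ is the graph of $h_\beta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro2}]
For large $\beta$, $\Gamma_\beta$ avoids any given compact subset of $\{u\neq0\}$. Together with Theorem \ref{thm1}, this gives the convergence in $B_1\setminus\Sing(u)$.

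Let $K\subset B_1$ be compact and let $r$ be small. Since $\cH^{n-1}(\Sing(u))=0$, we can cover $\Sing(u)\cap K$ by finitely many balls of radii $s_l<r/2$ with $\sum s_l^{n-1}\leq r$. In each ball, $\Gamma_\beta\cap\{\rho_\beta>r\}$ lies on at most $N^2$ graphs with Lipschitz constant at most $1$. By \eqref{weak} on a neighborhood of $K$, the area of $\Gamma_\beta$ in the union of these balls is therefore at most $Cr$. So no area concentrates on $\Sing(u)$.
\end{proof}

\end{document}
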